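\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{mainprop}[mainthm]{Proposition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rmk}{Remark}

\newcommand{\hb}{\partial^h}
\newcommand{\vb}{\partial^v}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\BDiff}{\mathrm{BDiff}}
\newcommand{\BO}{\mathrm{BO}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\CE}{\mathrm{CE}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\MT}{\mathbf{MT}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
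\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\ZZ}{\mathbb Z}
\DeclareMathOperator*{\colim}{colim}

\title{\Large\bfseries\scshape stable moduli spaces of manifold triads\\ away from the middle dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We describe the homology of the moduli space of a $d$-dimensional manifold triad $(N,\hb N,\vb N)$ after stabilization by $S^p\times D^{d-p}$, for all $p\geq 3$ and $d\geq 2p+2$, provided $N$ is built on $\vb N$ from handles of index less than $2p$. The fundamental group is arbitrary. The same statement for $d=2p+1$ is a theorem of Lobo Fernandes. The new cases include all triads of even dimension at least $8$ for which $(N,\hb N)$ is $2$-connected. We deduce a stable diffeomorphism classification and show that its hypothesis on handles is sharp for every $d$ and $p$. For $d=2p+1$ this gives a counterexample asked for by Lobo Fernandes.
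\end{abstract}

\tableofcontents

\section{Introduction and statement of results.}

A \emph{manifold triad} is a compact smooth $d$-manifold $N$ whose boundary is divided into two codimension zero pieces, the horizontal boundary $\hb N$ and the vertical boundary $\vb N$, which meet along their common boundary $\partial^{hv}N$. Its moduli space is the classifying space $\BDiff_{\vb}(N)$ of the group of diffeomorphisms that fix $\vb N$ pointwise. This paper computes the stable homology of such spaces.

\subsubsection*{Earlier work.}
Generalizing the theorem of Madsen and Weiss \cite{MW}, Galatius and Randal-Williams \cite{GRW14,GRW17} determined the homology of the moduli space of a $2n$-manifold with fixed boundary after stabilization by $S^n\times S^n$. Botvinnik and Perlmutter \cite{BP} found a counterpart for boundary connected sums of $S^n\times D^{n+1}$. Lobo Fernandes \cite{Lob} extended it to all triads of dimension $2n+1\geq 7$ such that $(N,\hb N)$ is $1$-connected. His theorem has since been applied to diffeomorphisms of solid tori \cite{LM} and complemented by homological stability \cite{LN}.

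In all of these results the stabilizing sphere has the middle dimension of an even-dimensional manifold, namely of $N$ or of $\hb N$. For other spheres, Perlmutter \cite{Per} proved homological stability in a range of cases, without identifying the stable homology. We show that for triads neither the parity of the dimension nor the middle dimension plays a role.

\subsubsection*{The main result.}
Fix integers $p$ and $d$, and let $V_g$ be the boundary connected sum of $g$ copies of $S^p\times D^{d-p}$. If $\partial^{hv}N\neq\emptyset$, boundary connected sum near a point of $\partial^{hv}N$ defines
\[
\BDiff_{\vb}(N_\infty):=\operatorname*{hocolim}_g\ \BDiff_{\vb}(N\natural V_g).
\]
Call a map of pairs $(X,X')\to(Y,Y')$ \emph{full} if $X'\to Y'$ is $p$-connected and the map $X\cup_{X'}Y'\to Y$ from the homotopy pushout is $(d-p)$-connected. Two Moore--Postnikov factorizations write the tangent classifier of $N$ as
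\begin{equation}\label{eq:MP}
(N,\hb N)\longrightarrow (B,B^\partial)\overset{\Theta}{\longrightarrow}(\BO(d),\BO(d-1)),
\end{equation}
where the first map is full, and the components $\theta$ and $\theta^\partial$ of $\Theta$ have $(d-p-1)$-truncated and $(p-1)$-truncated fibers respectively.

For any map of pairs $\Theta$, let $\MT\Theta$ be the cofiber of the map of Thom spectra $\Sigma^{-1}\MT\theta^\partial\to\MT\theta$. A compact $(d-1)$-manifold $P$ with a $\Theta$-structure determines a point of $\Omega^{\infty-1}\MT\Theta$ by the Pontrjagin--Thom construction. We write $\Omega^\infty_P\MT\Theta$ for the space of paths from this point to the basepoint. Any $\Theta$-nullbordism of $P$ identifies it with $\Omega^\infty\MT\Theta$. It carries an action of the group-like monoid $\Aut_P(\Theta)$ of self-equivalences of $(B,B^\partial)$ under $(P,\partial P)$ and over $(\BO(d),\BO(d-1))$.

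\begin{mainthm}\label{thm:A}
Let $p\geq 3$ and $d\geq 2p+2$. Let $N$ be a connected $d$-dimensional triad such that $\partial^{hv}N\neq\emptyset$ and $(N,\hb N)$ is $(d-2p)$-connected. Put $P=\vb N$ and let $\Theta$ be as in \eqref{eq:MP}. Then the Pontrjagin--Thom map to the homotopy orbits
\[
\BDiff_{\vb}(N_\infty)\longrightarrow\left(\Omega^\infty_P\MT\Theta\right)_{\Aut_P(\Theta)}
\]
is acyclic onto the path component it hits.
\end{mainthm}

\begin{rmk}\leavevmode
\begin{enumerate}[label=(\roman*),itemsep=2pt]
\item For $d=2p+1$ the same statement is \cite[Thm.~A]{Lob}. We do not use or reprove that case.
\item The connectivity hypothesis says that $N$ is built on $\vb N$ from handles of index less than $2p$. In this form it does not involve $d$.
\item For $d=2n\geq 8$ and $p=n-1$, the hypothesis is that $(N,\hb N)$ is $2$-connected. Examples are the complement of a disc in a closed $2$-connected $2n$-manifold, and $X\times D^3$ for any closed connected $(2n-3)$-manifold $X$, with a disc as vertical boundary.
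\item If $N$ is an $h$-cobordism, then $B$ is the $p$-th Moore--Postnikov stage of $N\to\BO(d)$ and $B^\partial$ is pulled back from it. Thus $\Aut_P(\Theta)$ is contractible and the target is $\Omega^\infty\Sigma^\infty B_+$ (compare \cite[Prop.~3.1]{GMTW}).
\end{enumerate}
\end{rmk}

\subsubsection*{Stable moduli spaces of nullbordisms.}
Theorem~\ref{thm:A} follows from a version with tangential structures. We call $\Theta$ \emph{spherical} if the triad $(D^d,S^{d-1},\emptyset)$ has a $\Theta$-structure, and we fix one. Pulling back $\BO(d-1)\to\BO(d)$ to a point gives the pair $(*,S^{d-1})$, so this choice gives a $\Theta$-structure to every framed triad, with no condition on the framing along the horizontal boundary. Let $\cN(P)$ be the moduli space of $\Theta$-triads $N$ with vertical boundary $P$ for which $(N,\hb N)\to(B,B^\partial)$ is full. Boundary connected sum with a framed $V_1$ is a self-map $\sigma$ of $\cN(P)$, whose telescope we denote by $\cN(P)[\sigma^{-1}]$.

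\begin{mainthm}\label{thm:B}
Let $p\geq3$ and $d\geq 2p+2$. Suppose that $\Theta$ is spherical, $B^\partial$ is path-connected, and $(B,B^\partial)$ is $(d-2p)$-connected. If $\partial P\neq\emptyset$ and $\cN(P)\neq\emptyset$, then
\[
\cN(P)[\sigma^{-1}]\longrightarrow\Omega^\infty_P\MT\Theta
\]
is acyclic.
\end{mainthm}

\subsubsection*{Stable diffeomorphism classification.}
On path components we obtain a classification in the style of Kreck \cite{Kre} and \cite[Cor.~C]{Lob}.

\begin{maincor}\label{cor:C}
Let $p\geq 3$ and $d\geq 2p+2$. Let $N_0$ and $N_1$ be connected $d$-dimensional triads with the same vertical boundary $P$, where $\partial P\neq\emptyset$, such that both pairs $(N_i,\hb N_i)$ are $(d-2p)$-connected. Suppose that
\begin{enumerate}[label=(\alph*),itemsep=1pt]
\item $\chi(N_0)=\chi(N_1)$, and
\item the stable normal bundles have full lifts $(N_i,\hb N_i)\to(Y,Y^\partial)$ to a pair over $\BO$, which agree on $P$, such that $N_0\cup_P(-N_1)$ vanishes in the relative normal bordism group $\Omega_d(Y,Y^\partial)$.
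\end{enumerate}
Then $N_0\natural V_g$ and $N_1\natural V_g$ are diffeomorphic relative to $P$ for some $g$.
\end{maincor}

\subsubsection*{On the assumptions.}
The connectivity hypothesis of Theorem~\ref{thm:B} and Corollary~\ref{cor:C} cannot be weakened.

\begin{mainprop}\label{prop:D}
Let $p\geq 2$ and $d\geq 2p+1$. There are $d$-dimensional triads $N_0$ and $N_1$, with a disc as vertical boundary and with connected horizontal boundary, such that $(N_i,\hb N_i)$ is $(d-2p-1)$-connected and \textup{(a)} and \textup{(b)} hold, but $N_0\natural V_g$ and $N_1\natural V_g$ are not homotopy equivalent for any $g$.
\end{mainprop}

For $d=2p+1$ this shows that \cite[Cor.~C]{Lob} fails without $1$-connectivity, as was suggested in the introduction of that paper. Our main results do not cover $p=2$ or non-spherical structures, and we prove no range of homological stability.

\subsubsection*{The method.}
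The outline is that of Galatius and Randal-Williams: perform surgery on a cobordism category, prove a form of stable stability, and group complete. The difficulty is that the surgeries now use half-discs of dimension up to $d-p$, which general position cannot make disjoint. We replace general position by a multiple disjunction theorem for half-discs with free boundary, which we derive from the theorems of Goodwillie \cite{Goo90} and Goodwillie--Klein \cite{GK}. It says exactly that our spaces of surgery data are hypercovers. We replace parameterized surgery moves by a formal lemma, in which a natural homotopy is adjoined to the cobordism category.

Several ideas are borrowed. Comparing two spaces by fibering both over a space of local surgery data goes back to \cite{MW}. Resolutions by parallel handles, their use to turn a handle followed by its reverse into a stabilization, and the Moore--Postnikov argument of Section~\ref{sec:proofs} come from \cite{GRW17}, and were adapted to triads in \cite{Lob}.

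\subsubsection*{Structure of the paper.}
Section~\ref{sec:prelim} fixes notation and lists the results we quote. Section~\ref{sec:handles} studies embeddings of handles, and Section~\ref{sec:surgery} uses them to simplify the cobordism category. Section~\ref{sec:stable} proves stable stability and carries out the group completion. The results above are deduced in Section~\ref{sec:proofs}.

\section{Cobordisms and handles.}\label{sec:prelim}

This section collects the definitions and known results that we need. Until the end of Section~\ref{sec:stable} we fix $p$, $d$ and $\Theta$ as in Theorem~\ref{thm:B}, assume that some compact triad has a full $\Theta$-structure, and put
\[c:=d-2p\geq 2.\]
We work with $\infty$-categories, so limits, colimits and fibers are homotopical. A map is $n$-connected if its fibers are $(n-1)$-connected. The half-disc $D^k_+$ has flat face $\partial_0D^k_+$ and round face $\partial_1D^k_+$.

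\subsection{The cobordism category.}
Let $D$ be a framed $(d-1)$-dimensional half-disc. The objects of $\cC$ are the compact $(d-1)$-dimensional $\Theta$-manifolds $P$ that contain $D$ as a neighborhood of a boundary point. The space $\cC(P,Q)$ is the moduli space of $\Theta$-triads $W$ with $\vb W=P\sqcup Q$ that contain the \emph{strip} $D\times[0,1]$. By Genauer's theorem \cite{Gen}, and since the strip does not affect the classifying space \cite[\S3.1]{Lob}, there is an equivalence
\begin{equation}\label{eq:genauer}
|\cC|\simeq\Omega^{\infty-1}\MT\Theta,
\end{equation}
natural in $\Theta$. All handles and embeddings avoid the strip. Equivalently, we cut it out and count the new boundary as vertical. This changes the spaces below only by cells of dimension at least $d-2$, which affects none of our connectivity conditions.

Suppose $D'$ is a framed manifold that agrees with $D$ near $\partial_1D$ and contains a new copy of $D$. Replacing $D$ by $D'$ is an endofunctor of $\cC$. A framed cobordism between two such manifolds, which is cylindrical near $\partial_1D$ and contains a strip, gives a natural transformation. In particular $(D\times[0,1])\natural V_1$ gives $\sigma:\id\to\id$.

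\begin{lemma}\label{lem:sigma}
Suppose $\partial P\to B^\partial$ is $1$-connected, and let $D''\subset P$ be a half-disc on which the $\Theta$-structure comes from a framing. Any endomorphism of $P$ obtained from the cylinder by replacing $D''\times[0,1]$ with a framed $(D''\times[0,1])\natural V_1$ is homotopic to $\sigma$.
\end{lemma}
\begin{proof}
The frame bundle of $\partial P$ maps to that of $\theta^\partial$ by a $1$-connected map. So up to a reflection, which extends over $V_1$, the framed half-disc $D''$ is isotopic to $D$. Framings of $V_1$ relative to a disc form a torsor for $\pi_p\mathrm{SO}(d)$. Twisting by elements of $\pi_p\mathrm{SO}(d-p)$ acts transitively on them, as $d-p>p$.
\end{proof}

\subsection{Handles and connectivity.}
For an object $X$ put $\hb X=\partial X$. For an object or morphism $X$ let
\[\widehat X:=X\cup_{\hb X}B^\partial.\]
We say that $X$ is \emph{$(a,b)$-connected} if $\hb X\to B^\partial$ is $a$-connected and $\widehat X\to B$ is $b$-connected. Thus full means $(p,d-p)$-connected.

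There are three types of handles \cite{BNR,Lob}. An \emph{interior} $k$-handle $D^k\times D^{d-k}$ is attached along a sphere in the interior of an object $P$. A \emph{right} $k$-handle $D^k\times D_+^{d-k}$ is attached along a sphere in $\partial P$, and its core is horizontal. A \emph{left} $k$-handle $D^k_+\times D^{d-k}$ is attached along a neat disc $\partial_1D^k_+\subset P$, and $\partial_0D^k_+\times D^{d-k}$ is horizontal. The following table lists the cells that a handle attaches, and its dual, which is the same handle seen from the other end.
\begin{equation}\label{eq:table}
\begin{array}{l|c|c|l}
\text{handle}&\text{cell in }\hb X&\text{cell in }\widehat X&\text{dual handle}\\\hline
\text{right, index }k&e^k&\text{none}&\text{left, index }d-k\\
\text{interior, index }k&\text{none}&e^k&\text{interior, index }d-k\\
\text{left, index }k&e^{k-1}&e^k&\text{right, index }d-k
\end{array}
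\end{equation}
A \emph{family} is a morphism $h:P\to P_h$ made of finitely many disjoint handles of one type and index. Note that $W'\circ h$ is obtained from $W'$ by attaching the dual handles. Once a type is fixed, we write $sX\to B^s$ for the map $\hb X\to B^\partial$ in the case of right handles and for $\widehat X\to B$ otherwise. A $k$-handle then always attaches a $k$-cell to $sX$.

\begin{lemma}\label{lem:excision}
Let $X$ be $(a,b)$-connected with $a\geq2$ and $b\geq1$, and put $e=\min(b-1,c)$. Then $(X,\hb X)$ is $e$-connected, and $\hb X\to X\times_{\widehat X}B^\partial$ is $(a+e-1)$-connected.
\end{lemma}
\begin{proof}
The map $B^\partial\to\widehat X$ is $e$-connected, because $B^\partial\to B$ is $c$-connected. It is the cobase change of $\hb X\to X$ along an equivalence of fundamental groupoids, so $\hb X\to X$ is $e$-connected too. The second claim is the Blakers--Massey theorem.
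\end{proof}

\subsection{Results that we quote.}
\begin{enumerate}[label=(Q\arabic*),itemsep=3pt]
\item\label{Q:cubes} \cite[Props.~1.6, 1.18]{Goo92}. Let $X\to Y$ be a map of cubes. Viewed as a cube, it is $n$-cartesian if and only if all its fiber cubes are. If it and $Y$ are $n$-cartesian, so is $X$. It is $n$-cartesian if $X$ is $n$-cartesian and $Y$ is $(n+1)$-cartesian.
\item\label{Q:hyper} \cite[\S A.5.3]{Lur}. A semi-simplicial space all of whose matching maps are surjective on $\pi_0$ has contractible realization. A map of simplicial spaces all of whose relative matching maps are surjective on $\pi_0$ is an equivalence on realizations.
\item\label{Q:wall} \cite[Thm.~3]{Wal71}. If $W$ is a connected $n$-dimensional triad and $(W,\hb W)$ is $e$-connected with $e\leq n-4$, then $W$ is built on $\vb W$ from handles of index at most $n-e-1$.
\item\label{Q:hudson} \cite[Thm.~1]{Hud72}, see also \cite[Thm.~5.13]{BP}. Let $K\to W$ be a map of PL triads of dimensions $k\leq n-3$ and $n$ which is an embedding near $\vb K$. If $(K,\hb K)$ is $(2k-n)$-connected and $(W,\hb W)$ is $(2k-n+1)$-connected, then it is homotopic relative to $\vb K$ to an embedding. Moreover, smooth concordance implies isotopy in codimension at least $3$ \cite{Hud70}.
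\item\label{Q:GK} \cite[Thms.~A, B]{GK}. Let $M$ be an $n$-manifold with $n\geq4$, let $A_1,\dots,A_r\subset M$ be disjoint submanifolds of handle codimensions $j_i$, and let $\Sigma=\sum(j_i-2)$. If $U$ has handle dimension $m$, the cube $S\mapsto\Emb(U,M\setminus A_S)$ is $(1-m+\Sigma)$-cartesian. For $r\geq2$ the cube $S\mapsto\Emb(A_S,M)$ is $(3-n+\Sigma)$-cartesian, and for this only the parts of the $A_i$ in $\partial M$ need to be embedded beforehand. Those parts are kept fixed, and handle dimensions are taken relative to them.
\item\label{Q:good} \cite[Thm.~D]{Goo90}, in the form given in \cite[\S2]{GKK}. If moreover $U\subset M$ is disjoint from the $A_i$, and $n-m\geq3$ and all $j_i\geq3$, then the cube of concordance embedding spaces $S\mapsto\CE(U,M\setminus A_S)$ is $(n-m-2+\Sigma)$-cartesian.
\end{enumerate}

\section{Embedding handles.}\label{sec:handles}

The aim of this section is Proposition~\ref{prop:resolution}, which says that a sufficiently connected cobordism contains a contractible space of parallel copies of a given handle. Its main input is a disjunction theorem for left handles.

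\subsection{Multiple disjunction with free boundary.}
A \emph{half-disc} in a triad $W$ is a map $(D^k_+,\partial_0D^k_+)\to(W,\hb W)$ that embeds $\partial_1D^k_+$ neatly in $\vb W$. Homotopies and isotopies of half-discs fix $\partial_1D^k_+$ and may move $\partial_0D^k_+$ in $\hb W$.

\begin{lemma}\label{lem:hudson}
Let $W$ be a connected $n$-dimensional triad with $(W,\hb W)$ $e$-connected, and let $k\leq n-3$.
\begin{enumerate}[label=(\roman*),itemsep=1pt]
\item Let $W'$ be the complement of a neighborhood of disjoint embedded $k$-dimensional half-discs or neat discs, with the new boundary counted as vertical. Then $(W',\hb W')$ is $e$-connected.
\item If $e\geq 2k-n+1$, any finite collection of $k$-dimensional half-discs that are disjoint on $\partial_1D^k_+$ is homotopic to a collection of disjoint smooth embeddings.
\item If $e\geq 2k-n+2$, any homotopy between two embedded $k$-dimensional half-discs can be deformed to an isotopy.
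\end{enumerate}
\end{lemma}
\begin{proof}
We have $W\simeq W'\cup_{\hb W'}\hb W$, and $\hb W$ is obtained from $\hb W'$ by attaching cells of dimension $j=n-k\geq3$. This gives (i).

For a single half-disc, \ref{Q:hudson} provides a PL embedding that is smooth near $\partial_1D^k_+$. Since $D^k_+$ is a collar on $\partial_1D^k_+$, the vector bundle structure on its normal block bundle extends from $\partial_1D^k_+$. Hence the embedding can be smoothed \cite[\S6]{RS}, and for the same reason the resulting smooth structure on $D^k_+$ is standard. For several half-discs, embed all but the last one and form $W'$. The map $\hb W'\to W'\times_W\hb W$ is $(e+j-2)$-connected by Blakers--Massey, and $e+j-2\geq k-1$. So the last half-disc can be homotoped into $W'$, and embedded there by (i). This proves (ii).

A homotopy is a $(k+1)$-dimensional half-disc in $W\times[0,1]$. By (ii) it can be deformed to a concordance. Applying concordance implies isotopy, first in $\hb W$ and then in $W$, proves (iii).
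\end{proof}

\begin{prop}\label{prop:disj}
Let $H_s$, for $s$ in a finite set $\Lambda$ with $|\Lambda|\geq2$, be $k$-handles of one type with disjoint attaching regions in the vertical boundary of a $d$-dimensional triad $W$. For $S\subset\Lambda$ let $X_S=\Emb(H_S,W)$ be the space of disjoint embeddings of the handles in $S$ that fix attaching regions and preserve horizontal boundaries.
\begin{enumerate}[label=(\roman*),itemsep=1pt]
\item For right or interior handles with $k\leq p$, the cube $X$ is $0$-cartesian.
\item For left handles with $k\leq d-3$, the cube $X$ is $1$-cartesian, provided $W$ is connected and $(W,\hb W)$ is $e$-connected with $e=\max(2,2k-d+2)$.
\end{enumerate}
\end{prop}
\begin{proof}
Part (i) is the second statement of \ref{Q:GK}, applied in $\hb W$ or in $W$. The estimate is at least $d-2k-2\geq0$.

For (ii), put $j=d-k$, and let $M_\Lambda$ be the limit of the $X_S$ over proper subsets $S$. We must show that the fibers of $X_\Lambda\to M_\Lambda$ are non-empty and connected. View $W$ as a cobordism, trivial on the boundary, from $P=\vb W$ to $R=\hb W$. Then $H_s$ becomes $A_s\times[0,1]$, where $A_s=D^{k-1}\times D^j\subset P$, and the end $A_s\times\{1\}$ moves in $R$.

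\smallskip\noindent\textit{Non-empty fibers are connected.}
Fix $x,y\in X_\Lambda$. Let $G_S$ be the space of diffeomorphisms $f$ of $W$, fixed near $P$, with $fx_s=y_s$ for all $s\in S$. By isotopy extension, the fiber of $G_S\to G_\emptyset$ over the identity is the space of paths from $x$ to $y$ in $X_S$. So if $G$ is $0$-cartesian, every path from $x$ to $y$ in $M_\Lambda$ lifts to $X_\Lambda$, which is what we need.

By Lemma~\ref{lem:hudson}(i) and \ref{Q:wall}, the complement of $x(H_\Lambda)$ is built on $P\setminus A_\Lambda$ from handles of index at most $m=d-e-1\leq 2j-3$. Let $U$ be the union of these handles and a collar of $P$. The complement of $U$ in $W$ is a collar of $R$ in which $x$ is a product. Restriction to the handles of $U$ is a map of cubes
\[G_S\longrightarrow\Emb(U,W\setminus y(H_S)).\]
By \ref{Q:GK} the target is $(1-m+|\Lambda|(j-2))$-cartesian, hence $0$-cartesian. Consider the cube of fibers over an embedding of $U$ that avoids $y(H_\Lambda)$. If this embedding does not extend to a diffeomorphism of $W$, all the fibers are empty. Otherwise a choice of extension identifies them with fibers of the restriction maps $C(R)\to\CE(A_S,R)$ from the concordance group of $R$.

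By \ref{Q:cubes} it remains to see that the cube $S\mapsto\CE(A_S,R)$ is $1$-cartesian. Single out $t\in\Lambda$. The spaces $\CE(A_S,R)$ are connected by \ref{Q:hudson}, and the fibers of forgetting $A_t$ form the cube $S\mapsto\CE(A_t,R\setminus A_S)$. By \ref{Q:good} this is $|\Lambda|(j-2)$-cartesian.

\smallskip\noindent\textit{All fibers are non-empty.}
The map $M_\Lambda\to\prod_sX_{\{s\}}$ is a composite of base changes of the maps $X_S\to M_S$ with $2\leq|S|<|\Lambda|$. By induction on $|\Lambda|$ it is bijective on $\pi_0$. Finally, $X_\Lambda\to\prod_sX_{\{s\}}$ is surjective on $\pi_0$ by parts (ii) and (iii) of Lemma~\ref{lem:hudson}, because an embedding of a left handle is determined by its core up to contractible choice.
\end{proof}

\subsection{Handles with $\Theta$-structure.}
For a family $h:P\to P_h$ and $W\in\cC(P,Q)$, let $\cE(h,W)$ be the fiber over $W$ of
\[h^*:\cC(P_h,Q)\to\cC(P,Q).\]
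By isotopy extension, it is the space of embeddings of the handles of $h$ in $W$, together with a path from the induced $\Theta$-structure to the given one. The path is chosen on each handle separately, so Proposition~\ref{prop:disj} also holds for these spaces.

\begin{defn}
A $k$-handle is \emph{admissible} if it is right or interior with $k\leq p$, or left with $p\leq k\leq d-p-1$. A morphism $W$ is \emph{ready} for it if $W$ is $(k,0)$-connected in the right case, and $(p,k)$-connected in the other two cases.
\end{defn}

If $W$ is ready for an admissible left $k$-handle, then $(W,\hb W)$ is $\min(k-1,c)$-connected by Lemma~\ref{lem:excision}, and
\[\min(k-1,c)\geq\max(2,2k-d+2).\]
So Lemma~\ref{lem:hudson} and Proposition~\ref{prop:disj} apply whenever $W$ is ready.

\begin{prop}\label{prop:exist}
Let $h$ be a family of admissible $k$-handles and let $W$ be ready. Then every choice of lifts of the $k$-cells of $h$ along $sW\to B^s$, relative to their boundaries, is realized up to homotopy by a point of $\cE(h,W)$. In particular $\cE(h,W)\neq\emptyset$. If $h$ is a single left handle and $W$ is $(p,k+1)$-connected, then $\cE(h,W)$ is connected.
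\end{prop}
\begin{proof}
Lifts exist because $sW\to B^s$ is $k$-connected. By Proposition~\ref{prop:disj} we may assume that $h$ is a single handle. For a right handle, a lift determines a formal immersion of its horizontal face in $\hb W$. Smale--Hirsch theory turns this into an immersion, and general position into an embedding, as $2k<d-1$. For an interior handle, first compress the lift along the $p$-connected map $W\to\widehat W$, then argue in the same way.

For a left handle the bundle data can be ignored. Indeed, forgetting a $\Theta$-structure to its underlying map of pairs has fibers $\Omega^kS^{d-1}$, which are simply connected. A lift of the core half-disc along $(W,\hb W)\to(B,B^\partial)$ is the same as a lift of a $(k-1)$-cell along the composite
\[\hb W\longrightarrow W\times_{\widehat W}B^\partial\longrightarrow W\times_BB^\partial,\]
and a lift along the second map is a lift of the $k$-cell along $\widehat W\to B$. By Lemma~\ref{lem:excision} the first map is $k$-connected, since $k\leq p+c-1$. So any lift of the $k$-cell comes from a half-disc, which we embed by Lemma~\ref{lem:hudson}(ii). If $W$ is $(p,k+1)$-connected, the composite is $k$-connected, so the space of lifts of the half-disc is connected. Then so is $\cE(h,W)$, by Lemma~\ref{lem:hudson}(iii).
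\end{proof}

\subsection{Parallel copies.}
Split off an interval from the transverse disc of each handle of a family $h$. A finite union $J$ of subintervals determines a smaller family $h_J\subset h$, consisting of parallel copies of $h$. This is functorial for inclusions of such unions and invariant under isotopy. The space of order-preserving embeddings of $q+1$ intervals into $q'+1$ intervals is equivalent to the set of monotone maps $[q]\to[q']$. We therefore obtain a coaugmented cosimplicial object $h_\bullet:P\to P_\bullet$ of $\cC$, in which $h_q$ consists of $q+1$ copies of $h$ and each coface attaches one more copy.

\begin{prop}\label{prop:resolution}
If $h$ is a family of admissible handles and $W$ is ready, then $|\cE(h_\bullet,W)|$ is contractible.
\end{prop}
\begin{proof}
There is a vertex by Proposition~\ref{prop:exist}. For $q\geq1$, the matching map is a composite of base changes of the maps $X_S\to M_S$ of Proposition~\ref{prop:disj}, where $S$ runs over the sets of handles that meet all $q+1$ copies of $h$. So it is surjective on $\pi_0$, and \ref{Q:hyper} applies.
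\end{proof}

\begin{lemma}\label{lem:improve}
Let $P$ be an $(a,b)$-connected object.
\begin{enumerate}[label=(\roman*),itemsep=1pt]
\item If $a<p$, there is a family of right $(a+1)$-handles for which all $P_q$ are $(a+1,0)$-connected.
\item If $a\in\{p-1,p\}$ and $b\leq d-p-2$, there is a family of $(b+1)$-handles for which all $P_q$ are $(a,b+1)$-connected. They can be taken to be interior if $b<p$, and left if $b\geq a$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $k$ be the index in question. Since some compact triad is full, $B^\partial$ has a finite $p$-skeleton and $(B,B^\partial)$ has a finite relative $(d-p)$-skeleton. By Wall's finiteness argument \cite{Wal65}, attaching finitely many $k$-cells makes $sP\to B^s$ $k$-connected. In the right and interior cases these cells are realized by $\Theta$-handles by ordinary surgery below the middle dimension \cite[\S4.1]{GRW14}. In the left case, Lemma~\ref{lem:excision} represents their attaching maps by maps $(D^b,S^{b-1})\to(P,\partial P)$. These can be made disjoint embeddings by Lemma~\ref{lem:hudson}(ii) for $P\setminus D$, as $\min(b-1,c)\geq 2b-d+2$. As before, there is no obstruction to the bundle data. The claims about $P_q$ follow from \eqref{eq:table}.
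\end{proof}

\section{Surgery on the cobordism category.}\label{sec:surgery}

In this section we replace $\cC$ by a subcategory of highly connected manifolds. Let $\cC(a,a';b,b')$ be the subcategory of $(a,b)$-connected objects and those morphisms $W:P\to Q$ for which $\partial Q\to\hb W$ is $(a'-1)$-connected and $\widehat Q\to\widehat W$ is $(b'-1)$-connected. Put
\[\cG:=\cC(p,p;d-p-1,d-p).\]

\begin{thm}\label{thm:surgery}
The map $|\cG|\to|\cC|$ is an equivalence.
\end{thm}

We use the filtration
\[
\cC=\cC(0,0;0,0)\supset\cC(0,1;0,0)\supset\cC(1,1;0,0)\supset\dots\supset\cC(p,p;0,0)\supset\cC(p,p;0,1)\supset\dots\supset\cG.
\]
Each step $\cB\supset\cA$ changes one pair of indices, either from $(k-1,k)$ to $(k,k)$ or from $(k,k)$ to $(k,k+1)$. We treat it with $k$-handles. These are right handles for the first pair of indices. For the second pair they are interior if $k\leq p$ and left if $k>p$. They are always admissible, and \eqref{eq:table} gives the following facts.
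\begin{enumerate}[label=(F\arabic*),itemsep=2pt]
\item\label{F:ready} Every morphism of $\cB$ with target in $\cA$ is ready.
\item\label{F:objects} Attaching such handles to an object of $\cA$ gives an object of $\cA$.
\item\label{F:iff} If $h$ is a family of such handles, then $W'\circ h$ satisfies the conditions on morphisms of $\cA$ if and only if $W'$ does, and likewise for $\cB$.
\end{enumerate}
For \ref{F:iff}, note that the dual handles attach cells of dimension at least $p+1$ to $\hb W'$. They attach cells of dimension at least $p+2$ to $\widehat{W'}$ in the interior case, and none in the left case.

\subsection{Surgery on objects.}
\begin{prop}\label{prop:objects}
For a step from $(k-1,k)$ to $(k,k)$, the map $|\cA|\to|\cB|$ is an equivalence.
\end{prop}
\begin{proof}
Here $\cA$ is a full subcategory. Given $P\in\cB$, Lemma~\ref{lem:improve} provides a family $h$ with all $P_q\in\cA$. By \ref{F:ready}, \ref{F:iff} and Proposition~\ref{prop:resolution}, the semi-simplicial space $\cA(P_\bullet,Q)$ has realization $\cB(P,Q)$, naturally in $Q\in\cA$. Therefore
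\[|P/\cA|\simeq\colim_{Q\in\cA}\cB(P,Q)\simeq\Big|\colim_{Q\in\cA}\cA(P_\bullet,Q)\Big|\simeq *,\]
and Quillen's Theorem A applies.
\end{proof}

\subsection{Adjoining a natural homotopy.}
Let $\cB$ be any $\infty$-category with an endofunctor $T$ and natural transformations $u,v:\id\to T$. The spaces $\cB(T^mP,Q)$ form a semi-cubical space, whose faces $t_i=0$ and $t_i=1$ precompose with $u$ and $v$ in the $i$-th factor of $T^m$. Its realization is glued from the spaces $\cB(T^mP,Q)\times[0,1]^m$.

\begin{lemma}\label{lem:formal}
Let $\cA\subset\cB$ be a subcategory that contains all objects, is preserved by $T$, and contains the components of $u$ and $v$. If $|\cA(T^\bullet P,Q)|\to|\cB(T^\bullet P,Q)|$ is an equivalence for all $P$ and $Q$, then so is $|\cA|\to|\cB|$.
\end{lemma}
\begin{proof}
Let $\mathcal K$ be the category $0\rightrightarrows1$. The data $(\id,T,u,v)$ form a functor $\cB\times\mathcal K\to\cB$, and we take the pushout
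\[\cB^\sharp:=\cB\cup_{\cB\times\mathcal K}(\cB\times[1]).\]
Realization preserves pushouts, so $|\cB^\sharp|=|\cB|\cup_{|\cB|\times S^1}(|\cB|\times D^2)$. The attaching map is the identity on $|\cB|\times\{*\}$, and hence an equivalence on each slice. It follows that there is a fiber sequence
\[|\cB|\longrightarrow|\cB^\sharp|\longrightarrow S^2.\]
The same holds for $\cA$, compatibly. It thus suffices to show that $\cA^\sharp\to\cB^\sharp$ is an equivalence. It is essentially surjective, so we only need to identify $\cB^\sharp(P,Q)$ with $|\cB(T^\bullet P,Q)|$.

A presheaf on $\cB^\sharp$ is a presheaf $G$ on $\cB$ with a homotopy between $u^*,v^*:T^*G\to G$, and $\cB^\sharp(-,Q)$ is the free such object on $\cB(-,Q)$. For any $G$, let $R(P)=|G(T^\bullet P)|$, with skeleta $R_m$. Adding an innermost coordinate gives a homotopy $T^*R\times[0,1]\to R$ from $u^*$ to $v^*$. It exhibits $R_{m+1}$ as the result of attaching $T^*R_m\times[0,1]$ to $R_m$ along
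\[T^*R_m\times\{0,1\}\ \cup\ T^*R_{m-1}\times[0,1].\]
By induction on $m$, a map from $R_0=G$ to a presheaf with such a homotopy extends, uniquely up to contractible choice, to a map from $R$ that preserves the homotopies. So $R$ is free on $G$.
\end{proof}

\subsection{Surgery on morphisms.}
Consider a step from $(k,k)$ to $(k,k+1)$. Let $u:D\to TD$ be a trivially attached $k$-handle of the relevant type. Let $v:D\to TD$ be the reverse of the $(k+1)$-handle of that type which cancels it. Up to homotopy, $TD$ is a wedge of one or two spheres, each of which survives in exactly one of $u$ and $v$. So $u$ and $v$ have framings that agree on $TD$, and we obtain an endofunctor $T$ of $\cC$ with $u,v:\id\to T$.

By \ref{F:objects} and \ref{F:iff}, $u$ lies in $\cA$. So does $v$, because its dual is a $(k+1)$-handle. Since $TW\circ u\simeq u\circ W$, it follows from \ref{F:iff} that $T$ preserves $\cA$ and $\cB$.

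A point of $\cE(u^m,W)$ is a factorization $W\simeq W'\circ u^m$. We call $W'\circ v^m$ the \emph{surgery} of $W$ along it. The space $s(W'\circ v^m)$ is obtained from $sW'$ by attaching $(k+1)$-cells along the cores of $u^m$, each closed up by a fixed disc in $sP$. By Proposition~\ref{prop:exist}, these cells can be made to represent any $m$ given classes in $\pi_{k+1}(B^s,sW)$.

\begin{prop}\label{prop:morphisms}
For a step from $(k,k)$ to $(k,k+1)$, the map $|\cA|\to|\cB|$ is an equivalence.
\end{prop}
\begin{proof}
First, every $W:P\to Q$ in $\cB$ has a surgery that lies in $\cA$. Indeed, the finite pair $(sW,sQ)$ is $(k-1)$-connected, and it becomes $k$-connected after killing finitely many classes in $\pi_k(sW,sQ)$. These come from $\pi_{k+1}(B^s,sW)$, because $sQ\to B^s$ is $k$-connected. For $k=0$ this means joining every component to the basepoint.

Now fix $P$ and $Q$, and choose a strict model for the semi-cubical space $X_m=\cB(T^mP,Q)$. Let $X'_m=\cA(T^mP,Q)$, which is a union of components. Define
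\[Y_{m,q}\subset\coprod_{m_0,\dots,m_q\geq0}X_{m+m_0+\dots+m_q}\]
as follows. The new coordinates are the outermost ones, and they form $q+1$ consecutive blocks. We require, for each $i$, that the face given by $v$ on block $i$ and by $u$ on the other blocks lies in $X'_m$. Then $Y$ is semi-cubical in $m$, and semi-simplicial in $q$, where $d_i$ applies $u$ to block $i$. Applying $u$ to all blocks is an augmentation $Y_{m,\bullet}\to X_m$.

Its fiber over any point has a vertex, by the first paragraph. The higher matching maps of the fiber are surjective on $\pi_0$ as in Proposition~\ref{prop:resolution}, since each condition involves only one block. By \ref{Q:hyper}, $|Y|\to|X|$ is an equivalence. So is $|Y'|\to|X'|$, where $Y'$ is the preimage of $X'$.

For $\tau\in[0,1]$ define $K_\tau:|Y|\to|X|$ by sending $(y,t,\lambda)\in Y_{m,q}\times[0,1]^m\times\Delta^q$ to the point of the cube $y$ with coordinates $t$ in the first $m$ places, and with coordinates $\tau\lambda_i/\max_j\lambda_j$ throughout block $i$. This respects faces, and $K_0$ is the augmentation. At $\tau=1$ some block has all its coordinates equal to $1$, and the corresponding face lies in $X'$ by \ref{F:iff}. So $K_1$ lands in $|X'|$. Again by \ref{F:iff}, every $K_\tau$ maps $|Y'|$ into $|X'|$. Hence $K_1K_0^{-1}$ is a homotopy inverse to $|X'|\to|X|$, and Lemma~\ref{lem:formal} applies.
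\end{proof}

Theorem~\ref{thm:surgery} follows from Propositions~\ref{prop:objects} and~\ref{prop:morphisms}.

\section{Stable stability and group completion.}\label{sec:stable}

Let $\cF(P,Q)\subset\cC(P,Q)$ consist of the full morphisms, and let $\Pi(P,Q)$ be the space of paths from $P$ to $Q$ in $|\cC|$. Since $\sigma$ is natural, it acts on the bifunctor $\cC(-,-)$. For a $\sigma$-invariant union of components $Z\subset\cC(P,Q)$ we get a map $Z[\sigma^{-1}]\to\Pi(P,Q)[\sigma^{-1}]\simeq\Pi(P,Q)$. The goal of this section is the following.

\begin{thm}\label{thm:main}
For all objects $P$ and $Q$ of $\cC$, the map $\cF(P,Q)[\sigma^{-1}]\to\Pi(P,Q)$ is acyclic.
\end{thm}

Consider a map between two such spaces $Z$ that is given by composing with a morphism. We call it a \emph{stable equivalence} if, after inverting $\sigma$, it induces isomorphisms on the homology of the fibers over $\Pi$. Stable equivalences have the $2$-out-of-$3$ property and are preserved by geometric realization.

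\begin{lemma}\label{lem:shift}
Precomposition with $\sigma$ is a stable equivalence $Z\to Z$.
\end{lemma}
\begin{proof}
Pre- and postcomposition with $\sigma$ commute, and they are homotopic compatibly with the maps to $\Pi$. On the local system formed by the homology of the fibers of $Z\to\Pi$, they therefore have the same kernel and the same image. So each is invertible on the colimit along the other.
\end{proof}

Suppose that $P,Q\in\cG$. Then $\cF(P,Q)\subset\cG(P,Q)$, and precomposition with a morphism of $\cG$ preserves fullness. For $W\in\cF(P,Q)$, the manifolds $W$, $P$, $Q$ and their horizontal boundaries are connected with fundamental group $\pi=\pi_1(B)$. As in Lemma~\ref{lem:excision},
\begin{equation}\label{eq:conn}
(Q,\partial Q)\text{ is $c$-connected,}\qquad (W,\hb W\cup Q)\text{ is $(d-p-1)$-connected,}
\end{equation}
and likewise with $P$ in place of $Q$. Fullness and the conditions on objects are symmetric under turning cobordisms around, so the statements about them below have mirror images at the outgoing end.

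\subsection{A trivial $p$-handle.}
Let $T$, $u$ and $v$ be those of the last step of the filtration. Thus $TP=P\natural(S^p\times D^{d-p-1})$, $u$ is a trivial left $(d-p-1)$-handle, and $v$ is a trivial right $p$-handle. Let $r:TP\to P$ be the reverse of $v$. It is a left $(d-p)$-handle attached along $\{*\}\times D^{d-p-1}$, and the framing of $TD$ extends uniquely over it. We have $r\circ u\simeq\id$, and $r\circ v\simeq\sigma$ by Lemma~\ref{lem:sigma}.

The handle $r$ is not admissible, and Proposition~\ref{prop:resolution} does not apply to it. We show that its conclusion holds stably.

\begin{prop}\label{prop:null}
Let $P,Q\in\cG$ and $W\in\cF(TP,Q)$. Then $|\cE(r_\bullet,W)|$ is non-empty, and its map to $|\cE(r_\bullet,\sigma W)|$ is nullhomotopic.
\end{prop}
\begin{proof}
\textit{Step 1: a single handle.} The morphism $W\circ u$ is full, so $\cE(u,W\circ u)$ is connected by Proposition~\ref{prop:exist}. Both $W$ and $W\circ u\circ r$ are points of it. Hence $W\simeq W\circ u\circ r$, so $\cE(r,W)\neq\emptyset$.

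We may therefore assume that $W$ contains a framed copy $L=D^p\times K$ of $r$, where $K=D^{d-p}_+$. We take $L$ to be attached over one subinterval, and form the parallel copies $r_\bullet$ over a later one. Let
\[\Delta=\{0\}\times\partial_1(\tfrac12K)\subset L.\]
This is a neat disc of codimension $p+1$ in $W$, and it is parallel to the boundary. Let $W_\Delta$ be the complement of a tubular neighborhood of $\Delta$. We count its new boundary as horizontal, and give it the $\Theta$-structure that comes from the framing of $L$. Let $\cE^\Delta_\bullet\subset\cE(r_\bullet,W)$ consist of the embeddings that avoid this neighborhood. There are maps
\[|\cE(r_\bullet,W)|\overset{\alpha}{\longleftarrow}|\cE^\Delta_\bullet|\overset{\beta}{\longrightarrow}|\cE(r_\bullet,W_\Delta)|.\]

\smallskip\noindent\textit{Step 2: $\alpha$ is an equivalence.} Let $H_1,\dots,H_q$ be parallel copies of $r$, with $q\geq1$. By \ref{Q:hyper} we must show that the $(q+1)$-cube
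\[(S,\delta)\longmapsto\Emb(H_S,W\setminus\delta),\qquad S\subset\{1,\dots,q\},\quad\delta\in\{\emptyset,\Delta\},\]
is $0$-cartesian. Let $\overline W$ be the triad $W$ with $Q$ made horizontal, and let $M=\hb W\cup Q$ be its horizontal boundary. The corresponding cube for $\overline W$ is $0$-cartesian. For $q=1$ this holds because $\Delta$ can be isotoped into an arbitrarily small half-ball. For $q\geq2$ it is a map between two $1$-cartesian cubes. This follows from \eqref{eq:conn}, Lemma~\ref{lem:hudson}(i) and Proposition~\ref{prop:disj}(ii), since $p\geq3$ gives $d-p-1\geq 2(d-p)-d+2$.

Let $Y_{S,\delta}$ be the space of pairs consisting of $x\in\Emb(H_S,\overline W\setminus\delta)$ and an embedding of $Q$ in $M\setminus(\delta\cup x(H_S))$ that is fixed near the strip. By \eqref{eq:conn} and \ref{Q:wall}, $Q$ has handle dimension at most $2p-2$. So by \ref{Q:GK}, the fiber cubes of $Y_{S,\delta}\to\Emb(H_S,\overline W\setminus\delta)$ are cartesian of degree
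\[1-(2p-2)+q(p-2)+(p-1)=(q-1)(p-2)\geq0.\]
Thus $Y$ is $0$-cartesian. The cube we want is the fiber of $Y_{S,\delta}\to\Emb(Q,M\setminus\delta)$ over the inclusion. The target does not depend on $S$, so it is $\infty$-cartesian, and \ref{Q:cubes} finishes this step.

\smallskip\noindent\textit{Step 3: two descriptions of $\beta\alpha^{-1}$.} We can isotope $\Delta$, with its framed neighborhood, into the strip. In that position no handle meets it, so $\alpha$ is the identity, $W_\Delta$ is $\sigma W$, and $\beta$ is the stabilization map. So $\beta\alpha^{-1}$ is equivalent to the map in the statement.

On the other hand, choose a smooth function $\lambda:D^p\to[\frac13,1]$ that equals $\frac13$ near $0$ and $1$ near $\partial D^p$. The map $(x,y)\mapsto(x,\lambda(x)y)$ on $L$ extends by the identity to a self-embedding $\rho$ of the pair $(W,\hb W)$. It is isotopic to the identity relative to the attaching regions of $r_\bullet$, and its image avoids $\Delta$. Hence composition with $\rho$ represents $\alpha^{-1}$.

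The image of $\rho$ also avoids a neighborhood of $\{0\}\times(K\setminus\frac12K)$. In $W_\Delta$ this neighborhood is a framed left $(d-p)$-handle, attached where $L$ was. So it is a vertex that can be placed in front of every simplex in the image of $\beta\rho$. This cones off $\beta\rho$.
\end{proof}

\begin{prop}\label{prop:additivity}
For $P,Q\in\cG$, the maps $v^*:\cF(TP,Q)\to\cF(P,Q)$ and $r^*:\cF(P,Q)\to\cF(TP,Q)$ are stable equivalences.
\end{prop}
\begin{proof}
As $r\circ v\simeq\sigma$, it suffices to treat $\varepsilon=v\circ r$. This is the cylinder on $TP$ with the disc $\{*\}\times D^{d-p-1}\times\{\frac12\}$ drilled out. Form parallel copies $r_\bullet:TP\to P_\bullet$ away from this disc, and let $Z_q\subset\cC(P_q,Q)$ be the preimage of $\cF(TP,Q)$. By Proposition~\ref{prop:null}, $|Z_\bullet|\to\cF(TP,Q)$ becomes an equivalence after inverting $\sigma$.

Since the supports are disjoint, $\varepsilon$ extends to an endomorphism $\varepsilon_\bullet$ of $P_\bullet$. In $P_q$ a parallel copy of the disc has been removed, so the disc is parallel to the boundary. Drilling it out is then boundary connected sum with $V_1$, and $\varepsilon_q\simeq\sigma$ by Lemma~\ref{lem:sigma}. By Lemma~\ref{lem:shift}, $\varepsilon^*$ is a stable equivalence on each $Z_q$, and hence on $|Z_\bullet|$.
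\end{proof}

\subsection{Stable stability.}
\begin{lemma}\label{lem:endo}
Every object of $\cG$ has a full endomorphism.
\end{lemma}
\begin{proof}
The cylinder $W$ is $(p,d-p-1)$-connected, so it is ready for $u$. Take a surgery of $W$ along finitely many generators of $\pi_{d-p}(B,\widehat W)$, which exist as in Lemma~\ref{lem:improve}.
\end{proof}

\begin{prop}\label{prop:stablestab}
For $Q\in\cG$, precomposition with any morphism $W:P\to P'$ of $\cG$ is a stable equivalence $\cF(P',Q)\to\cF(P,Q)$.
\end{prop}
\begin{proof}
If $w$ is a full endomorphism of $P'$, then $w\circ W$ is full as well. By $2$-out-of-$3$ we may assume that $W$ is full. Take homology with coefficients in $\ZZ\pi$. The pair $(W,P)$ is $(p-1)$-connected, and by \eqref{eq:conn} and duality its cohomology with any coefficients vanishes above degree $p$. So $H_*(W,P)$ is concentrated in degree $p$, where it is finitely generated and stably free. The same holds for $H_*(W,P')$. After composing $W$ with a power of $\sigma$, we may assume that both modules are free.

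The maps $\pi_{p+1}(B^\partial,\hb W)\to H_p(\hb W,\partial P)\to H_p(W,P)$ are surjective, the first because $\partial P\to B^\partial$ is $p$-connected and the second by \eqref{eq:conn}. By Proposition~\ref{prop:exist} we can write $W\simeq W_1\circ v^n$, where the cores of $v^n$ form a basis of $H_p(W,P)$. Then $H_*(W_1,T^nP)=0$, and duality gives
\[H_*(\hb W_1,\partial P')\cong H_*(W,P').\]
The map $\hb W_1\to B^\partial$ is still $p$-connected. So the mirror image of the same argument gives $W_1\simeq r^m\circ W_2$, where the cores of the dual handles form a basis of $H_p(\hb W_1,\partial P')$.

Now both $\hb W_2$ and $W_2$ are $h$-cobordisms, of dimension at least $7$. Hence $W_2$ is invertible as a cobordism. It is then invertible in $\cC$, since a cylinder with any $\Theta$-structure is. As $W\simeq r^m\circ W_2\circ v^n$, Proposition~\ref{prop:additivity} completes the proof.
\end{proof}

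\subsection{Proof of Theorem~\ref{thm:main}.}
\textit{The case $P,Q\in\cG$.} Choose a full endomorphism $w$ of $Q$, and define a presheaf on $\cG$ by
\[G(P)=\colim\big(\cG(P,Q)[\sigma^{-1}]\overset{w}{\longrightarrow}\cG(P,Q)[\sigma^{-1}]\overset{w}{\longrightarrow}\cdots\big).\]
Composition with $w$ lands in $\cF(P,Q)$, so we may replace $\cG$ by $\cF$ in this formula. By the mirror image of Proposition~\ref{prop:stablestab} for full morphisms, $\cF(P,Q)[\sigma^{-1}]\to G(P)$ is a homology isomorphism on the fibers over $\Pi(P,Q)$.

The fibers of $G\to\Pi(-,Q)$ form a functor $\Phi$ on the category of elements of the presheaf $\Pi(-,Q)$ on $\cG$. This category is weakly contractible by Theorem~\ref{thm:surgery}. By Proposition~\ref{prop:stablestab}, $\Phi$ takes all morphisms to homology equivalences. So each value of $\Phi$ has the homology of $\colim\Phi\simeq\colim G$. The latter is contractible, because $G$ is a filtered colimit of representable presheaves. The fibers are therefore acyclic, as required.

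\smallskip\noindent\textit{Removing right $p$-handles.} Let $Q$ be arbitrary, let $P$ be $(p-1,d-p-1)$-connected, and let $h:P\to P_h$ be a single right $p$-handle. We claim that the theorem for $(P_h,Q)$ implies it for $(P,Q)$.

The handle is a half-ball, so we may assume that its $\Theta$-structure comes from a framing. The framing extends over the reverse handle $h^\dagger:P_h\to P$. By \eqref{eq:table}, precomposition with $h$ or $h^\dagger$ preserves fullness. Form parallel copies $h_\bullet:P\to P_\bullet$ disjoint from $h$, and let $Z_q\subset\cC(P_q,Q)$ be the preimage of $\cF(P,Q)$. Then $|Z_\bullet|\simeq\cF(P,Q)$ by Proposition~\ref{prop:resolution}. On $P_q$ the handle $h$ is trivially attached, so $h^\dagger\circ h$ becomes homotopic to $\sigma$ by Lemma~\ref{lem:sigma}. As in Proposition~\ref{prop:additivity}, it follows that the composite
\[\cF(P,Q)\to\cF(P_h,Q)\to\cF(P,Q)\]
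is a stable equivalence. So the homology of each fiber for $P$ is a retract of that of a fiber for $P_h$, which proves the claim.

By \eqref{eq:table}, $P_h$ is again $(p-1,d-p-1)$-connected, and by Lemma~\ref{lem:improve}(i) finitely many such handles turn $P$ into an object of $\cG$. So for fixed $Q$, if the theorem holds for all $P\in\cG$, it holds for all $(p-1,d-p-1)$-connected $P$.

\smallskip\noindent\textit{Removing the other handles.} Let $h$ be a family of admissible handles on $P$, of index less than $p$ if they are right or interior. By \eqref{eq:table}, $W'\circ h$ is full if and only if $W'$ is. Full morphisms are ready, so Proposition~\ref{prop:resolution} gives $\cF(P,Q)\simeq|\cF(P_\bullet,Q)|$. Hence the theorem for all $(P_q,Q)$ implies it for $(P,Q)$.

Using Lemma~\ref{lem:improve}, we now induct downwards on the connectivity of $P$, from $(p-1,d-p-1)$ to $(p-1,0)$ and then to $(0,0)$. Every object is $(0,0)$-connected. This proves the theorem for arbitrary $P$ and $Q\in\cG$. The mirror image of the last two steps removes the condition on $Q$.\qed

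\section{Proofs of the main results.}\label{sec:proofs}

We now deduce the statements of the introduction from Theorem~\ref{thm:main}, and construct the examples that show sharpness.

\subsection{Stable homology.}
\begin{proof}[Proof of Theorem~\ref{thm:B}]
Choose a half-disc in $P$ at the point where we stabilize. Since $B^\partial$ is connected, its $\Theta$-structure is homotopic to that of $D$, possibly after a reflection. Let $Q$ be a framed $(d-1)$-disc. Cutting out the strip identifies $\cF(P,Q)$ with $\cN(P)$, because $P\natural Q\cong P$. By \eqref{eq:genauer}, and since $Q$ bounds a half-ball, $\Pi(P,Q)\simeq\Omega^\infty_P\MT\Theta$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
For $\Theta$ as in \eqref{eq:MP}, every lifting problem of a full map against $\Theta$ has a contractible space of solutions. To see this, lift to $B^\partial$ first and then to $B$. The map $(*,*)\to(*,S^{d-1})$ is full. So $\Theta$ is spherical, and the spherical structure is determined up to contractible choice by the $\Theta$-structure on a half-disc in $P$. In particular $\sigma$ is $\Aut_P(\Theta)$-equivariant. The space $B^\partial$ is connected, and $(B,B^\partial)$ is $(d-2p)$-connected because $(N,\hb N)$ is. By Theorem~\ref{thm:B}, the map
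\[\big(\cN(P)[\sigma^{-1}]\big)_{\Aut_P(\Theta)}\longrightarrow\big(\Omega^\infty_P\MT\Theta\big)_{\Aut_P(\Theta)}\]
is acyclic, since taking homotopy orbits does not change the fibers.

Let $N'$ be a triad with a full $\Theta$-structure $\ell$ extending that of $P$. By the lifting property, composition with $\ell$ identifies the space of self-maps of $(B,B^\partial)$ under $(P,\partial P)$ and over $(\BO(d),\BO(d-1))$ with the space of $\Theta$-structures on $N'$ relative to $P$. The equivalences correspond to the full structures, by uniqueness of Moore--Postnikov factorizations. So the full structures form a torsor for $\Aut_P(\Theta)$. It follows that $\cN(P)_{\Aut_P(\Theta)}$ is the disjoint union of the spaces $\BDiff_{\vb}(N')$, over the diffeomorphism classes of such $N'$. Thus $\BDiff_{\vb}(N_\infty)$ is a path component of the source above.
\end{proof}

\subsection{Stable diffeomorphism classification.}
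Let $(Y,Y^\partial)$ be a pair of path-connected spaces over $\BO$. Let $\Theta$ be its pullback to $(\BO(d),\BO(d-1))$ along the map classifying the stable inverse. It is spherical, and a normal structure on a triad is full if and only if the corresponding $\Theta$-structure is. The functor $W\mapsto\chi(W,P)$ on cobordisms $W:P\to Q$ gives a homomorphism $\chi:\pi_0\MT\Theta\to\ZZ$.

\begin{lemma}\label{lem:pi0}
The map $\pi_0\MT\Theta\to\Omega_d(Y,Y^\partial)\oplus\ZZ$ given by the bordism class and $\chi$ is injective.
\end{lemma}
\begin{proof}
Let $\theta':B'\to\BO(d)$ be the pullback of $Y^\partial$. The cofiber of $\Sigma^{-1}\MT\theta^\partial\to\MT\theta'$ is $\Sigma^\infty B'_+$, so there is a cofiber sequence
\[\Sigma^\infty B'_+\longrightarrow\MT\Theta\longrightarrow\MT\theta/\MT\theta'.\]
Since $\BO(d)\to\BO$ is $d$-connected and $(Y,Y^\partial)$ is $0$-connected, the last term has $\pi_0=\Omega_d(Y,Y^\partial)$. The first term has $\pi_0=\ZZ$. On this group $\chi$ is injective, because it takes the value $1$ on the disc $D^d$.
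\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
The structure $\Theta$ satisfies the hypotheses of Theorem~\ref{thm:B}, and $N_0$ and $N_1$ are points of $\cN(P)$. By (a), (b) and Lemma~\ref{lem:pi0}, they have the same image in $\pi_0\Omega^\infty_P\MT\Theta$. By Theorem~\ref{thm:B}, $\sigma^gN_0$ and $\sigma^gN_1$ lie in the same component of $\cN(P)$ for some $g$.
\end{proof}

\subsection{Sharpness.}
\begin{proof}[Proof of Proposition~\ref{prop:D}]
Let $\xi$ be the sum of the non-trivial line bundle over $\mathbb{RP}^{2p}$ and a trivial bundle of rank $d-2p-1$. Let $Y$ be its disc bundle and $Y^\partial=\partial Y$, which is connected. Let $N_0$ be the disc bundle of the pullback of $\xi$ along the collapse map
\[\mathbb{RP}^{2p}\,\sharp\,(S^p\times S^p)\to\mathbb{RP}^{2p},\]
and let $N_1=Y\natural V_2$. In both cases take a small disc, away from the modification, as the vertical boundary. The pairs $(N_i,\hb N_i)$ are $(d-2p-1)$-connected, and both Euler characteristics equal $1+2(-1)^p$.

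The collapse maps $(N_i,\partial N_i)\to(Y,\partial Y)$ are degree one normal maps. Both are normally bordant to the identity relative to the vertical disc, through the trace of the surgeries that remove the new summands. They are $p$-connected on horizontal boundaries and isomorphisms on fundamental groups. The maps $H_j(N_i,\hb N_i)\to H_j(Y,\partial Y)$ with $\ZZ[\pi_1Y]$-coefficients are bijective for $j<d-p$ and surjective for $j=d-p$. For $N_0$ this follows from the Thom isomorphism. So the collapse maps are full, and (b) holds.

Up to homotopy, boundary connected sum with $V_g$ wedges on $p$-spheres. It therefore preserves the rank of the cup product pairing
\[H^p(-;\mathbb F_2)\otimes H^p(-;\mathbb F_2)\to H^{2p}(-;\mathbb F_2)\cong\mathbb F_2.\]
This rank is $3$ for $N_0$ and $1$ for $N_1$.
\end{proof}

By Lemma~\ref{lem:pi0}, these two triads have the same image in $\pi_0\Omega^\infty_P\MT\Theta$. So the map of Theorem~\ref{thm:B} need not be injective on path components when $(B,B^\partial)$ is only $(d-2p-1)$-connected.

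\end{document}
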